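\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ELT}{Ending Lamination Theorem for Surface Groups}
\newtheorem*{FDT}{Finite Defect Theorem}
\numberwithin{equation}{section}

\newcommand{\Hy}{\mathbb H^3}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb C)}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bc}{\operatorname{bar}}

\begin{document}

\title{The ending lamination theorem via barycenters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that a Kleinian surface group is determined by its end invariants. Cusps and all combinations of geometrically finite and degenerate ends are allowed. The proof uses neither the complex of curves nor a model manifold. Two groups with the same invariants are compared by a barycenter map, whose Jacobian is at most $1$. Thurston's efficiency of pleated surfaces implies that this map loses only a finite amount of volume in each degenerate end, and a quasiconformal conjugacy follows.
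\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{The ending lamination theorem}

Thurston \cite{Th82} proposed that an open hyperbolic 3-manifold with finitely generated fundamental group can be recovered from its topology and from data attached to its ends. The central case is that of a \emph{Kleinian surface group}: a discrete, faithful representation $\rho:\pi_1(S)\to\PSL$ that is parabolic on $\partial S$, where $S$ is a compact, connected, oriented surface with $\chi(S)<0$. This case was settled by Minsky \cite{Mi10} and Brock--Canary--Minsky \cite{BCM}.

\begin{ELT}
Two Kleinian surface groups $\rho_1,\rho_2:\pi_1(S)\to\PSL$ with the same end invariants are conjugate in $\PSL$.
\end{ELT}

The purpose of this paper is to give a short proof of this theorem. We make no use of \cite{BCM}, of the results proved in \cite{Mi10}, or of the theory of the complex of curves. What we take from the theory of Kleinian groups is older: the description of ends by Thurston, Bonahon and Canary, Thurston's efficiency of pleated surfaces, and Sullivan's rigidity theorem. These are stated in Section \ref{background}.

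Our constants depend on $\rho_1$ and $\rho_2$. In particular we do not recover the uniform bilipschitz model of \cite{BCM}, which has applications beyond the classification.

\subsection{Earlier work}
The original proof builds a model manifold from the Masur--Minsky hierarchy \cite{MM} of the end invariants, maps it to the hyperbolic manifold by a Lipschitz map, and improves that map to a bilipschitz homeomorphism. The proofs of Bowditch \cite{Bow}, Rees \cite{Rees} and Soma \cite{So08} also pass through a model.

The work closest to ours is a later paper of Soma \cite{So19}, which derives the theorem from the principle that volume determines the geometry of an end. The idea of comparing the volumes of two ends with the same lamination is his. He works with straight simplices and bounded cohomology, in the manner of Gromov and Thurston.

We use instead the barycenter of Douady--Earle \cite{DE} and the Jacobian estimate of Besson--Courtois--Gallot \cite{BCG95,BCG96}. See \cite{FS} for natural maps associated to representations. Several other ingredients are borrowed. Barycentric simplices appear in Lafont--Schmidt \cite{LS}. Lemma \ref{height} is a form of Brock's upper bound for volume by pants distance \cite{Br}, proved with an averaging device from Gromov \cite{Gr}. The operation of realizing a curve system by a pleated surface and reading off its short curves is Minsky's short curve projection \cite{Mi01}. To our knowledge the wrapping estimate of Section \ref{wrapping} and the iteration of Section \ref{defect} are new.

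\subsection{Outline of the proof}
Let $N_j$ be the quotient manifold of $\rho_j$.

\subsubsection*{The natural map}
In Section \ref{barycenters} we construct a map $F:N_1\to N_2$ with $|\Jac F|\le1$, and likewise $G:N_2\to N_1$. The \emph{defects} are the functions $D_1=1-\Jac F$ and $D_2=1-\Jac G$. The main technical result is the Finite Defect Theorem, which says that they are integrable over each degenerate end.

\subsubsection*{Heights}
Fix such an end, and put a transverse measure on its lamination $\lambda$. In Section \ref{heights} we assign to every pants decomposition $P$ a height $H_j(P)$. Up to bounded error, it is the signed volume between a fixed surface in $N_j$ and a pleated surface adapted to $P$. There are pants decompositions with $i(P,\lambda)=O(e^{-t})$ and height $O(t)$, for every $t\ge 1$.

\subsubsection*{The iteration}
Let $P'$ be a short pants decomposition of the pleated surface in $N_1$ adapted to $P$. Since $\lambda$ has length zero in $N_1$, efficiency gives $i(P',\lambda)\le K\,i(P,\lambda)$. On the other hand, $H_2(P')$ is less than $H_1(P)$ by the total defect below the surface, up to bounded error. Now go back and forth between $N_1$ and $N_2$. A number of steps proportional to $t$ is needed to make the intersection with $\lambda$ large, while only $O(t)$ height is available. So the loss at each step is bounded, and the total defect is finite.

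Pleated surfaces are not embedded, so ``below'' must be counted with multiplicity. Section \ref{wrapping} shows that negative multiplicities contribute a bounded amount.

\subsubsection*{Rigidity}
Wherever $dF$ is large, the defect is bounded below on a ball of definite radius. Hence $F$ and $G$ are Lipschitz on the thick parts. In Section \ref{final} we extend them radially across the thin parts to obtain a quasi-isometry of $\Hy$, and apply Sullivan's theorem.

\section{Background and statements}\label{background}

In this section we fix notation and state the results on Kleinian groups that we use.

\subsection{Conventions}
Put $\Gamma=\pi_1(S)$. The interior of a compact surface $R$ is written $\dot R$. Hyperbolic structures $X$ on $\dot R$ are complete and of finite area. Each has a \emph{Bers pants decomposition} $P$, whose curves have length bounded in terms of $R$. By the collar lemma,
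\begin{equation}\label{collar}
i(P,\lambda)\le C\,\ell_X(\lambda)
\end{equation}
for every measured lamination $\lambda$. Here and below $C$ denotes a constant that may change from line to line.

A point of $\Hy$, or its image in the quotient, is \emph{$\ep$-thick} if no nontrivial element of the group moves it less than $\ep$. A bounded neighborhood of the $\ep$-thick part lies in the $\ep'$-thick part for some $\ep'>0$. We fix a Margulis constant $\ep_0$ for which the components of the thin part have disjoint closures.

Two noncommuting elements of $\Gamma$ generate a free group of rank two. We use Chuckrow's theorem \cite{Ch,Jo} that a limit of discrete, faithful representations of such a group is discrete and faithful.

\subsection{Ends}
Let $\rho$ be a Kleinian surface group, with quotient $N$ and domain of discontinuity $\Omega$. Let $N^0$ be $N$ with its cusp neighborhoods removed. The following description is due to Thurston \cite{ThN} and Bonahon \cite{Bon}; see \cite[\S2]{Mi10} for a summary.

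There is an orientation-preserving identification of $N$ with $\dot S\times\R$. The nonperipheral parabolics form a top and a bottom multicurve. The ends of $N^0$ correspond to the complementary subsurfaces $R$ of these two multicurves, and each end has a neighborhood $R\times[0,\infty)$. An end is of one of two kinds.

A \emph{geometrically finite} end faces a component of $\Omega/\rho(\Gamma)$, which is a marked Riemann surface of finite type. The distance to the convex core tends to infinity along the end.

A \emph{degenerate} end has an \emph{ending lamination}, which is minimal and fills $R$. If simple closed curves $\gamma_n\subset R$ converge projectively to any transverse measure on this lamination, then their geodesic representatives $\gamma_n^*$ exit the end.

The \emph{end invariants} are the two multicurves, the Riemann surfaces and the laminations. We need two further facts.

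\begin{theorem}[{\cite{ThN,Bon,Ca93}}]\label{potential}
If $\Omega\ne\emptyset$ then the limit set has measure zero. If $\Omega=\emptyset$ then every bounded subharmonic function on $N$ is constant.
\end{theorem}

\begin{theorem}[{\cite{ThN,Ca96}}]\label{filling}
Given $\ep,r>0$ there is $L$ such that every $\ep$-thick point of $\Hy$ within $r$ of the convex hull of the limit set is moved at most $L$ by two noncommuting elements.
\end{theorem}

The second statement is the usual consequence of the Filling Theorem. Outside a compact subset of $N$, such a point lies near an incompressible surface of curvature at most $-1$ and bounded area. On such a surface each thick point carries two noncommuting loops of bounded length.

From now on $\rho_1$ and $\rho_2$ have the same end invariants. Thus they have the same parabolic elements, and there is an equivariant conformal isomorphism $\varphi:\Omega_1\to\Omega_2$. Their degenerate ends correspond, with the same subsurface, the same lamination and the same side.

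\subsection{Efficiency and rigidity}
Let $\mu$ be a maximal geodesic lamination on $\dot R$ with finitely many leaves. The \emph{alternation number} $a(\mu,\gamma)$ of a simple closed geodesic $\gamma$ counts its crossings with closed leaves of $\mu$, together with the times it changes between turning left and turning right in consecutive triangles. At such a change, $\gamma$ passes within a bounded distance of the center of one of the two triangles. So for a fixed $\mu$ and a fixed hyperbolic structure $X_0$,
\begin{equation}\label{alternation}
a(\mu,\gamma)\le C\,\ell_{X_0}(\gamma).
\end{equation}

\begin{theorem}[{Efficiency of pleated surfaces \cite[Theorem 3.3]{ThII}}]\label{efficiency}
Given $R$ and $\ep>0$ there is $C$ with the following property. Let $\rho$ be a Kleinian surface group for $R$ in which every closed leaf of $\mu$ has length at least $\ep$, and let $\Sigma\to N_\rho$ be the pleated surface realizing $\mu$. Then every simple closed curve $\gamma$ satisfies
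\[
\ell_\Sigma(\gamma)\le \ell_\rho(\gamma)+C\,a(\mu,\gamma).
\]
\end{theorem}

\begin{theorem}[Sullivan \cite{Su}]\label{sullivan}
A quasiconformal conjugacy between finitely generated Kleinian groups that is conformal on the domain of discontinuity is a M\"obius transformation.
\end{theorem}

\section{Barycenter maps}\label{barycenters}

In this section we recall the estimate of Besson--Courtois--Gallot, use it to construct $F$ and $G$, and state the Finite Defect Theorem. All measures are probability measures on $S^2=\partial\Hy$.

\subsection{Families of measures}
Let $\nu_x$ be the visual measure at $x\in\Hy$, and let $n(x,\xi)$ be the unit vector at $x$ pointing to $\xi\in S^2$. If $m$ has no atoms, the $m$-average of the Busemann functions is proper and strictly convex. Its minimum point $y=\bc(m)$ is the \emph{barycenter} of $m$, and is characterized by
\begin{equation}\label{bar}
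\int n(y,\xi)\,dm(\xi)=0.
\end{equation}
Put $Q(m)=\int n\otimes n\,dm$, evaluated at $y$. This is a nonnegative symmetric operator with trace $1$ and norm less than $1$. Both $\bc$ and $Q$ are weakly continuous and natural under isometries, and $\bc(m)\to\xi$ as $m\to\delta_\xi$.

By symmetry, the $\nu_x$-average of the Busemann functions is an increasing function of the distance to $x$. Projection to a convex set decreases the distances to its points. Hence, for finite convex combinations,
\begin{equation}\label{hull}
\bc\Bigl(\sum p_k\nu_{x_k}\Bigr)\ \text{lies in the convex hull of the }x_k.
\end{equation}

We give the space of measures the Hellinger metric, which is the $L^2$ distance between the square roots of the densities with respect to any dominating measure. A \emph{$K$-Lipschitz family} on a Riemannian manifold is a locally $K$-Lipschitz map $x\mapsto m_x$ to the nonatomic measures. We use three rules.

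\begin{enumerate}
\item[(a)] The family $\nu_x$ multiplies the lengths of tangent vectors by exactly $1/\sqrt3$. Indeed, the logarithmic derivative of the square root of the Poisson kernel in the direction $v$ is $\langle v,n\rangle$.
\item[(b)] A Markov operator $m\mapsto\int\kappa(\xi)\,dm(\xi)$ does not increase distances, by the Cauchy--Schwarz inequality.
\item[(c)] Suppose that the families $m^k$ are $K$-Lipschitz, and that $p_k(x)$ are weights with sum $1$ such that $(\sqrt{p_k})$ is $c$-Lipschitz into $\ell^2$. Then $\sum p_km^k$ is $(K+c)$-Lipschitz. To see this, place the $m^k$ on disjoint copies of $S^2$ and apply (b).
\end{enumerate}
The hypothesis on the weights in (c) holds if they are proportional to functions $a_k$ with $|d\log a_k|\le 2c$. Using the weights $\cos^2$ and $\sin^2$, we may also \emph{blend} two families across a layer of definite width, at a bounded cost in the Lipschitz constant.

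\begin{lemma}[\cite{BCG95,BCG96}]\label{BCG}
If $m$ is a $K$-Lipschitz family on a 3-manifold, then $f=\bc\circ\, m$ is locally Lipschitz. Almost everywhere, with $q=\|Q(m_x)\|$,
\[
\|df\|\le\frac{2K}{1-q},\qquad |\Jac f|\le K^3\min\Bigl\{3\sqrt3,\ \frac4{\sqrt q}\Bigr\}.
\]
\end{lemma}

\begin{proof}
Write $m_x=u_x^2\,\zeta$ for a fixed nonatomic $\zeta$. By the implicit function theorem, the barycenter is a smooth function on the unit sphere of $L^2(\zeta)$. The covariant derivative of $n(\cdot,\xi)$ is $-(I-n\otimes n)$, so differentiating \eqref{bar} gives
\[
(I-Q)\,df=2\,\Lambda\circ du,\qquad\text{where }\Lambda(g)=\int n\,u\,g\,d\zeta .
\]
Since $\Lambda\Lambda^*=Q$, we obtain the first bound, and also
\[
|\Jac f|\le 8K^3\sqrt{\det Q}\,/\det(I-Q).
\]
Let $q\ge r\ge s$ be the eigenvalues of $Q$, so that $q+r+s=1$. Then
\[
\det(I-Q)=(q+r)(r+s)(s+q)\ge\tfrac89(qr+rs+sq)\ge\tfrac89\sqrt{3qrs}.
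\]
Also $r+s\ge2\sqrt{rs}$ and $(q+r)(s+q)\ge q$, so that $\det(I-Q)\ge 2q\sqrt{rs}$. These two inequalities give the second bound.
\end{proof}

\subsection{The natural maps}

\begin{lemma}\label{boundarymap}
There is a measurable map $\kappa$ from $S^2$ to the measures on $S^2$, equivariant from $\rho_1$ to $\rho_2$, such that the measures $m_x=\int\kappa(\xi)\,d\nu_x(\xi)$ have no atoms.
\end{lemma}

\begin{proof}
If $\Omega_1\neq\emptyset$, it has full measure, and we take $\kappa(\xi)=\delta_{\varphi(\xi)}$.

Suppose that $\Omega_1=\emptyset$. The action of a Kleinian group on $S^2$ with Lebesgue measure is amenable, so an equivariant measurable $\kappa$ exists \cite[\S4.3]{Zi}. For each $\xi$ the function $x\mapsto m_x(\{\xi\})$ is harmonic. The maximum $u(x)$ of these functions is continuous, bounded, subharmonic and invariant. By Theorem \ref{potential} it is constant. Suppose $u>0$. By the maximum principle, an atom of mass $u$ for one $m_x$ has mass $u$ for all of them. These atoms then form a finite nonempty $\rho_2(\Gamma)$-invariant set, which is impossible.
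\end{proof}

Define $F(x)=\bc(m_x)$, using the first choice of $\kappa$ whenever $\Omega_1\ne\emptyset$. This is a smooth equivariant map of $\Hy$, and we use the same letter for the maps it induces on quotients. Define $G$ in the same way with the two groups interchanged.

By rules (a) and (b), the family $m_x$ is $(1/\sqrt3)$-Lipschitz. So Lemma \ref{BCG} gives $|\Jac F|\le1$. The defects
\[
D_1=1-\Jac F,\qquad D_2=1-\Jac G
\]
therefore take values in $[0,2]$. With $q(x)=\|Q(m_x)\|$, the same lemma gives
\begin{equation}\label{dichotomy}
q\le\tfrac78\ \Longrightarrow\ \|dF\|\le10,\qquad\quad q\ge\tfrac34\ \Longrightarrow\ D_1\ge\tfrac19 .
\end{equation}

\begin{lemma}\label{ball}
If $\|dF(x)\|>10$, then $D_1\ge1/9$ on the ball of radius $1/200$ about $x$.
\end{lemma}

\begin{proof}
Along a unit speed path we have $|\dot m|\le2m$. Differentiate $\int\langle e,n\rangle^2dm$, where $e$ is a parallel unit vector along the image path. We find that $q$ changes at rate at most $2\|dF\|+2$, which is at most $22$ while $q\le7/8$. Since $q(x)>7/8$ and $22/200<1/8$, we have $q\ge3/4$ on the ball.
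\end{proof}

\subsection{The setting of one end}
Fix a degenerate end, with subsurface $R$, and choose a transverse measure $\lambda$ on its ending lamination. Let $M_j=\Hy/\rho_j(\pi_1R)$. A neighborhood of the end of $N_j^0$ lifts isometrically to $M_j$.

Identify $M_j$ with $\dot R\times\R$ so that this end lies at $+\infty$, and call the second coordinate the \emph{level}. The end is on the same side in $N_1$ and $N_2$. So, after reversing the orientation of $R$ if necessary, both identifications preserve orientation. In the cusp neighborhoods of $\partial R$ we arrange that the geodesic rays running into the cusp have constant level. The region between two levels has finite volume.

\begin{FDT}
For $j=1,2$, the integral of $D_j$ over $\dot R\times[0,\infty)\subset M_j$ is finite.
\end{FDT}

The proof occupies Sections \ref{heights}--\ref{defect}. In these sections all maps $\dot R\to M_j$ are in the homotopy class of the inclusion $f_0$ of level $0$. We take $f_0$ to be Lipschitz for a fixed hyperbolic structure $X_0$.

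\section{Heights of pants decompositions}\label{heights}

In this section we define the heights $H_j(P)$, and compute them with pleated surfaces on which $\lambda$ is short.

\subsection{Heights of surfaces}
The gradient of a Busemann function is a unit vector field of divergence $2$. So the volume form has a bounded primitive on each cusp neighborhood. Since $H^3(M_j)=0$ and the cusp neighborhoods have no second cohomology, we can choose a primitive $\eta_j$ on all of $M_j$ that is bounded on the cusp neighborhoods of $\partial R$.

Let $X$ be a hyperbolic structure on $\dot R$. Let $f:X\to M_j$ be locally Lipschitz, and Lipschitz near the cusps. It takes short horocycles to short loops, so it takes cusps into cusps. Its \emph{height} is
\[
h_j(f)=\int_X f^*\eta_j .
\]
Consider a homotopy between two such maps $f,f'$ whose tracks are geodesic segments near the cusps. Over a short horocycle it sweeps out a ruled annulus, with area at most the length of its boundary. This tends to $0$ as the horocycle moves out, so by Stokes' theorem
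\begin{equation}\label{stokes}
h_j(f')-h_j(f)=\text{the signed volume of the homotopy}.
\end{equation}

A \emph{$K$-admissible family} on $X$ is a $\rho_j$-equivariant $K$-Lipschitz family on the universal cover of $X$ that consists of visual measures near the cusps. Its height is the height of its barycenter map $X\to M_j$. Every $X$ carries a $K_0$-admissible family, for a universal $K_0$. Indeed, take the normalization of
\[
\sum_{\gamma\in\pi_1R}e^{-2d(x,\gamma x_0)}\,\nu_{\rho_j(\gamma)o},
\]
for any basepoints $x_0$ and $o$. Then blend it in each cusp with $\nu_{g(x)}$, where $g$ embeds that cusp isometrically in the corresponding cusp of $M_j$.

\begin{lemma}\label{height}
Given $K$ and $L$ there is $C=C(K,L,R)$ with the following property. Suppose that the curves of a pants decomposition have length at most $L$ on both $X$ and $X'$. Then the heights of any $K$-admissible families $m$ on $X$ and $m'$ on $X'$ differ by at most $C$.
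\end{lemma}

\begin{proof}
Suppose first that $X=X'$. The family $\cos^2\theta\,m+\sin^2\theta\,m'$ on $X\times[0,\pi/2]$ is $(K+1)$-Lipschitz. By Lemma \ref{BCG}, its barycenter map has volume at most $3\sqrt3(K+1)^3\frac\pi2\Area(X)$. By \eqref{hull} its tracks are geodesic near the cusps, so \eqref{stokes} applies.

In general it suffices to find one family that is uniformly admissible on both surfaces. Pairs of pants with bounded cuffs are uniformly bilipschitz away from the cuffs. So we can identify $X$ with $X'$, preserving markings, by a diffeomorphism that is uniformly bilipschitz outside collars of the pants curves, and also on outer layers of these collars of definite width.

On a lift of the collar of a curve $\delta$, choose a smooth function $t$ with $t(\delta x)=t(x)+1$. Consider the normalization of
\[
\sum_{k\in\mathbb Z}e^{-|t(x)-k|/A}\,\nu_{\rho_j(\delta)^ko},
\]
extended equivariantly to the other lifts. The collar is compact, so for large $A$ this family is $1$-Lipschitz in both metrics. Blend it with $m$ across the outer layers.
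\end{proof}

For each pants decomposition $P$, choose a surface on which its curves have length $1$, and a $K_0$-admissible family on that surface. Let $H_j(P)$ be the height of this family. By Lemma \ref{height}, any uniformly admissible family on a surface where $P$ has bounded length computes $H_j(P)$ up to bounded error.

\begin{lemma}\label{ray}
There are $C_0$ and pants decompositions $P_t$, for $t=1,2,\dots$, with
\[
i(P_t,\lambda)\le C_0e^{-t},\qquad H_1(P_t)\le C_0t .
\]
\end{lemma}

\begin{proof}
By the Hubbard--Masur theorem there is a Teichm\"uller ray $X_t$ along which the extremal length of $\lambda$ is a constant times $e^{-2t}$; see \cite{HM,Ga}. The square of the hyperbolic length is at most the area times the extremal length. So $\ell_{X_t}(\lambda)\le Ce^{-t}$. Let $P_t$ be a Bers pants decomposition of $X_t$. The first bound follows from \eqref{collar}.

Hyperbolic lengths change by a factor of at most $e^2$ in unit time \cite{Wo}. So $P_t$ has bounded length on $X_{t+1}$, and $|H_1(P_{t+1})-H_1(P_t)|$ is bounded.
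\end{proof}

\subsection{Pleated surfaces}
Theorem \ref{efficiency} requires closed leaves that are not too short. The next lemma supplies them.

\begin{lemma}\label{notshort}
There is $\ep_1>0$ such that, in every discrete, faithful representation of the free group $\langle a,b\rangle$, one of $b,\,a,\,ab,\,ab^2$ has translation length at least $\ep_1$.
\end{lemma}

\begin{proof}
Otherwise all four lengths tend to $0$ along a sequence of representations, so the traces $x,y,z$ of $a,b,ab$ are bounded. An irreducible pair is conjugate to
\[
\begin{pmatrix}x&-1\\1&0\end{pmatrix},\qquad\begin{pmatrix}0&\omega\\-\omega^{-1}&y\end{pmatrix},\qquad\text{where }\omega+\omega^{-1}=z .
\]
So we may pass to a limit. It is discrete and faithful, and all four elements are parabolic in it. Normalize $b$ to be translation by $1$. Then $\tr(ab^k)=\tr a+kc$, where $c$ is the lower left entry of $a$. This equals $\pm2$ for $k=0,1,2$, so $c=0$ and the group is solvable, a contradiction.
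\end{proof}

\begin{proposition}\label{pleat}
There is $C$ such that for every pants decomposition $P$ and $j=1,2$ there is a pleated surface $f:\Sigma\to M_j$, realizing a maximal lamination with finitely many leaves, with
\[
\ell_\Sigma(\lambda)\le C\,i(P,\lambda),\qquad |h_j(f)-H_j(P)|\le C .
\]
\end{proposition}

\begin{proof}
\emph{The marking.} Fix a representative of each of the finitely many mapping class group orbits of pants decompositions. Choose a mapping class $g$ taking one of them to $P$. Compose it with Dehn twists so that each Dehn--Thurston twist coordinate of $g^{-1}\lambda$ is at most the corresponding intersection number in absolute value. This is possible because $\lambda$ crosses every curve. Length is continuous and homogeneous in these coordinates, so on $X=gX_0$ we have
\begin{equation}\label{marking}
\ell_X(\lambda)\le C\,i(P,\lambda).
\end{equation}
Also $P$ has bounded length on $X$. The curves, triangulations and laminations below are the images under $g$ of finitely many choices made once on $X_0$. So constants depending on them are independent of $P$.

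\emph{The lamination.} If $R$ has boundary, take a triangulation $\tau$ of $R$ with one vertex on each boundary component. If $R$ is closed, take simple loops $a,b$ that cross once. By Lemma \ref{notshort}, one of the simple curves $b,a,ab,ab^2$, call it $e$, has length at least $\ep_1$ in $M_j$. Take a one-vertex triangulation $\tau$ with $e$ as an edge.

Assign to the vertices $v$ of the lifted triangulation points $y_v\in\Hy$, equivariantly. In the first case choose them deep in the corresponding horoballs, and in the second on the corresponding axes of $e$. Let $f_y$ be the map that is straight on each triangle, extended over the cusps by coning the boundary edges to the parabolic fixed points.

Now let the $y_v$ tend to the parabolic fixed points, or to the attracting ends of the axes. This is Thurston's spinning construction \cite{ThN,CEG}. The triangles adjacent to $\partial R$ or to $e$ collapse, as do the cones. The other triangles converge to the ideal triangles of a pleated surface $f:\Sigma\to M_j$. It realizes a maximal lamination $\mu$ with finitely many leaves, whose only possible closed leaf is $e$.

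\emph{The length of $\lambda$.} Choose weighted simple closed curves $t_n\gamma_n\to\lambda$. The loops $f_0(\gamma_n)$, with $\gamma_n$ geodesic in $X_0$, stay in a compact set, while the $\gamma_n^*$ exit the end. Projection to a geodesic from distance at least $d$ divides lengths by at least $\cosh d$. Hence $t_n\ell_{\rho_j}(\gamma_n)\to0$. Theorem \ref{efficiency} and \eqref{alternation} give
\[
\ell_\Sigma(\gamma_n)\le\ell_{\rho_j}(\gamma_n)+C\ell_X(\gamma_n).
\]
Multiply by $t_n$, pass to the limit, and apply \eqref{marking}.

\emph{The height.} Choose an equivariant partition of unity $(\psi_v^2)$ subordinate to the open stars of the vertices, with the $\psi_v$ Lipschitz. By rule (c), the family $\sum\psi_v^2\,\nu_{y_v}$ has a Lipschitz constant independent of the points $y_v$. If $R$ has boundary, attach a collar on which $f_y$ is the retraction to the boundary edge, and blend there with $\nu_{f_y(x)}$. Continue with $\nu_{f_y(x)}$ over the cusps. Once the boundary edges are short, the result is uniformly admissible on $X$.

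By \eqref{hull}, its barycenter map carries each cell into the same geodesic simplex as $f_y$ does. So the geodesic homotopy between the two maps has no volume, and $|h_j(f_y)-H_j(P)|\le C$.

Finally, $h_j(f_y)\to h_j(f)$. The triangles converge on compact subsets of $\Hy$, and their remaining parts have small area. These parts lie over a fixed compact subset of $M_j$ or in the cusp neighborhoods, where $\eta_j$ is bounded.
\end{proof}

\section{Wrapping}\label{wrapping}

A surface can wrap around a Margulis tube \cite{AC}, and then it encloses some points with negative multiplicity. In this section we show that the total volume so enclosed is bounded. Write $M$ for $M_1$ or $M_2$.

Let $f:\dot R\to M$ be proper, and properly homotopic to $f_0$. For $x$ not in its image, let $w_f(x)$ be the algebraic intersection number of $f$ with the vertical ray going up from $x$. Signs are chosen so that $w_0=w_{f_0}$ is $1$ below level $0$ and $0$ above it. The function $w_f$ is locally constant off the image, and a proper homotopy from $f_0$ to $f$ has degree $w_f(x)-w_0(x)$ over $x$.

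\begin{lemma}\label{index}
Let $U$ be a component of $M\setminus f(\dot R)$ on which $w_f$ is neither $0$ nor $1$. Then the image of $\pi_1(U)$ in $\pi_1(R)$ is cyclic.
\end{lemma}

\begin{proof}
Let $k$ be the value of $w_f$ on $U$, and suppose that the image is not cyclic. Then it contains two elements whose axes in the universal cover of $R$ cross. High powers of these generate a subgroup whose cover of $R$ has a one-holed torus as its core. By Scott's theorem \cite{Sc}, this core embeds in a finite cover of $R$. Pass to that cover, which does not change the values of $w_f$. We obtain loops $\alpha,\beta$ that miss the image of $f$, lie in $\{w_f=k\}$, and have projections $\bar\alpha,\bar\beta$ to $\dot R$ with $\bar\alpha\cdot\bar\beta\ne0$. Put everything in general position.

Let $A$ be the union of the vertical rays going up from $\alpha$, and $B$ the union of those going down from $\beta$. The composition of $f$ with the projection to $\dot R$ maps the 1-cycle $f^{-1}(A)$ to $\bar\alpha$ with degree $k$. This composition is homotopic to the identity, so $f^{-1}(A)$ is homologous to $k\bar\alpha$. A full vertical line has intersection number $1$ with $f$, so in the same way $f^{-1}(B)$ is homologous to $(1-k)\bar\beta$. Thus
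\[
f^{-1}(A)\cdot f^{-1}(B)=\pm k(1-k)\,\bar\alpha\cdot\bar\beta\ne0 .
\]
The left side is also the intersection number of $f$ with $A\cap B$. But $A\cap B$ is a finite union of vertical segments from $\alpha$ to $\beta$, and each contributes $\pm(k-k)=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{negative}
There is $C$ such that every pleated surface $f$ given by Proposition \ref{pleat} satisfies $\int_M\max(-w_f,0)\le C$.
\end{proposition}

\begin{proof}
Near the cusps, $f$ is a union of geodesic rays running into the cusps. Hence its level is bounded, and $u=\max(-w_f,0)$ is supported in a region of finite volume. By approximation we may take $f$ smooth and in general position, still of this form near the cusps, with area at most $a=2\pi|\chi(R)|+1$. Since $w_f$ jumps by $1$ across each sheet, $\int|\nabla u|\le a$.

Every cyclic group of isometries that occurs here fixes a point at infinity, and preserves the gradient of the Busemann function of that point. So by Lemma \ref{index}, each component $U$ of $\{w_f<0\}\setminus f(\dot R)$ carries a unit vector field of divergence $2$. Therefore $2\vol(U)\le\Area(\partial U)$. Each sheet is counted at most twice, so
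\[
\vol\{u>0\}\le a .
\]

The $(\ep_0/2)$-thick part $M'$ of $M$ is connected and unbounded. So there is $r$ such that every ball $B$ of radius $r$ centered in $M'$ has volume at least $2a$. Then $u$ vanishes on at least half of $B$. Buser's Poincar\'e inequality \cite{Bu} states that $\int_B|u-\bar u|\le C(r)\int_B|\nabla u|$, where $\bar u$ is the mean of $u$ on $B$. It follows that $\int_Bu\le2C(r)\int_B|\nabla u|$. Covering $M'$ by such balls with bounded overlap, we get $\int_{M'}u\le C$.

The $\ep_0$-thin part also carries a unit vector field $V$ of divergence $2$. Let $\chi$ be a Lipschitz cutoff supported there and equal to $1$ off $M'$. Integrating the divergence of $\chi uV$ gives
\[
2\int\chi u\le\int|\nabla u|+C\int_{M'}u\le C.\qedhere
\]
\end{proof}

\section{Proof of the Finite Defect Theorem}\label{defect}

We first show that a pleated surface on which $\lambda$ is short lies far out in the end. We then establish the basic step and iterate it.

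\begin{lemma}\label{exit}
For every $T$ there is $s>0$ such that a pleated surface $f:\Sigma\to M_j$ as in Proposition \ref{pleat}, with $\ell_\Sigma(\lambda)\le s$, lies above level $T$.
\end{lemma}

\begin{proof}
Consider a sequence with $\ell_{\Sigma_n}(\lambda)\to0$. Every point of $\Sigma_n$ outside its standard small cusp neighborhoods lies on a loop of bounded length homotopic to a Bers curve $\delta_n$. By \eqref{collar}, $i(\delta_n,\lambda)\to0$. Since $\lambda$ is minimal and filling, every projective limit of the $\delta_n$ is a measure on its support. So the geodesics $\delta_n^*$ exit the end.

Homotope the image of the loop to $\delta_n^*$ through loops of bounded length. These loops are not peripheral, so they avoid fixed deep neighborhoods of the cusps of $\partial R$. They eventually avoid every compact set, since only finitely many homotopy classes of bounded loops meet such a set. Hence for large $n$ they do not meet level $T$, and they lie above it with $\delta_n^*$. The rest of the surface consists of rays of constant level that start at points already considered.
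\end{proof}

Let $\Delta_j(T)$ be the integral of $D_j$ over $\dot R\times[0,T]\subset M_j$.

\begin{proposition}\label{step}
There are $K\ge2$ and $C_1$, and for each $T>0$ a number $s(T)>0$, with the following property. If $\{j,k\}=\{1,2\}$ and $i(P,\lambda)\le s(T)$, then $H_j(P)\ge-C_1$, and there is a pants decomposition $P'$ with
\[
i(P',\lambda)\le K\,i(P,\lambda),\qquad H_k(P')\le H_j(P)-\Delta_j(T)+C_1 .
\]
\end{proposition}

\begin{proof}
By symmetry we take $j=1$. Let $f:\Sigma\to M_1$ be given by Proposition \ref{pleat}, and let $P'$ be a Bers pants decomposition of $\Sigma$. The bound on $i(P',\lambda)$ follows from \eqref{collar}. Below, $O(1)$ denotes an error bounded independently of $P$ and $T$. By Proposition \ref{pleat} and \eqref{stokes},
\begin{equation}\label{H1}
H_1(P)=\int_{M_1}(w_f-w_0)+O(1).
\end{equation}
We claim that
\begin{equation}\label{H2}
H_2(P')=\int_{M_1}(w_f-w_0)\Jac F+O(1).
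\end{equation}

Let $m$ be the family defining $F$. If $R$ is closed, then $m\circ f$ is a $1$-admissible family on $\Sigma$ with barycenter map $F\circ f$. So $H_2(P')=h_2(F\circ f)+O(1)$. The claim follows by applying \eqref{stokes} to the image under $F$ of the geodesic homotopy from $f_0$ to $f$.

If $R$ has boundary, choose an orientation-preserving isometry $A$ from each cusp neighborhood of $\partial R$ in $M_1$ to the corresponding one in $M_2$, respecting the generators. Blend $m_x$ with $\nu_{A(x)}$ between depths $d$ and $d+1$ in these cusps. We get a family $m^d$ with barycenter map $F^d$. Its Lipschitz constant, and hence $|\Jac F^d|$, is bounded independently of $d$. The families $m^d\circ f$ and $m^d\circ f_0$ are uniformly admissible, so $h_2(F^d\circ f)=H_2(P')+O(1)$ and $h_2(F^d\circ f_0)=O(1)$. As before we obtain \eqref{H2} with $F^d$ in place of $F$. Since $w_f-w_0$ is integrable, the claim follows on letting $d\to\infty$.

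By Lemma \ref{exit}, we can choose $s(T)$ so that $f$ lies above level $T$. Then $w_f-w_0$ equals $0$ below level $0$, equals $1$ between levels $0$ and $T$, and equals $w_f$ above level $T$. Proposition \ref{negative} and \eqref{H1} now bound $H_1(P)$ from below. Since $0\le D_1\le2$, the same proposition gives
\[
H_1(P)-H_2(P')=\int_{M_1}(w_f-w_0)D_1+O(1)\ge\Delta_1(T)-O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Finite Defect Theorem]
Fix $T$. For large $t$, start with the pants decomposition $P_t$ of Lemma \ref{ray}. Apply Proposition \ref{step} with $j=1$ and $j=2$ alternately, $n$ times each, where $n=\lfloor t/(4\log K)\rfloor$. Every pants decomposition that arises has intersection with $\lambda$ at most
\[
K^{2n}C_0e^{-t}\le C_0e^{-t/2}.
\]
For large $t$ this is less than $s(T)$, so all the applications are legitimate. The last pants decomposition $P$ satisfies
\[
-C_1\le H_1(P)\le C_0t-n\bigl(\Delta_1(T)+\Delta_2(T)-2C_1\bigr).
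\]
Dividing by $n$ and letting $t\to\infty$, we get
\[
\Delta_1(T)+\Delta_2(T)\le 2C_1+4C_0\log K .
\]
The right side does not depend on $T$.
\end{proof}

\section{Proof of the ending lamination theorem}\label{final}

It remains to turn $F$ into a quasi-isometry. We control it first far from the convex core, then on the thick part, and finally we correct it on the thin part. Each statement about $F$ also holds for $G$, with the groups interchanged. Let $\mathcal C_j\subset\Hy$ be the convex hull of the limit set of $\rho_j$.

\subsection{The thick part}

\begin{lemma}\label{far}
As $d(x,\mathcal C_1)\to\infty$, we have $q(x)\to1/3$, $d(F(x),\mathcal C_2)\to\infty$ and $d(x,GF(x))\to0$.
\end{lemma}

\begin{proof}
Take a sequence of such points. Conjugate $\rho_1$ so that each is the point $o=(0,1)$ of the upper half-space, and $\Omega_1$ contains a disk $|z|<r_n$ with $r_n\to\infty$. Conjugate $\rho_2$ so that $\varphi(z)=z+O(z^3)$ at $0$. Univalent meromorphic functions on the unit disk with this normalization form a compact family. Rescaling, we see that $\varphi$ converges to the identity locally uniformly on $\mathbb C$, and hence so does $\varphi^{-1}$.

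Therefore $m_o=\varphi_*\nu_o\to\nu_o$ weakly. It follows that $Q(m_o)\to I/3$ and $F(o)\to o$, and in the same way $GF(o)\to o$. Finally, $\Omega_2$ contains larger and larger disks about $0$.
\end{proof}

\begin{proposition}\label{thick}
For every $\ep>0$ the following hold on the $\ep$-thick part of $\rho_1$.
\begin{enumerate}
\item $\|dF\|\le10$ outside a compact subset of $N_1$. In particular $dF$ is bounded.
\item $F$ takes values in the $\ep'$-thick part of $\rho_2$, for some $\ep'>0$.
\item The distance $d(x,GF(x))$, measured in $\Hy$, is bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) fails, there are $\ep$-thick points with $\|dF\|>10$ that exit an end of $N_1^0$, where we take the cusp neighborhoods small enough to miss them. By Lemma \ref{far} and \eqref{dichotomy}, this end is not geometrically finite. So the points lift to the corresponding cover $M_1$, with levels tending to $+\infty$. By Lemma \ref{ball}, $D_1\ge1/9$ on infinitely many disjoint embedded balls of a fixed radius above level $0$. This contradicts the Finite Defect Theorem.

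For (2) and (3), use Lemma \ref{far} to choose $r$ with the following property: if $d(x,\mathcal C_1)\ge r$, then $d(x,GF(x))\le1$ and $G$ is $10$-Lipschitz on the unit ball about $F(x)$. For such $x$, an element moving $F(x)$ by $\delta\le1$ moves $GF(x)$ by at most $10\delta$. Since $GF(x)$ is within $1$ of the $\ep$-thick part, $\delta$ is bounded below.

If $d(x,\mathcal C_1)<r$, then by Theorem \ref{filling} two noncommuting elements $\gamma,\gamma'$ move $x$ a bounded distance. By (1), they move $F(x)$ a bounded distance. The Margulis lemma now gives (2). By (1) for $G$, they also move $GF(x)$ a bounded distance.

Suppose that $d(x,GF(x))\to\infty$ along a sequence, and conjugate so that $x$ is constant. After passing to a subsequence, $\rho_1(\gamma)$ and $\rho_1(\gamma')$ converge, and $GF(x)$ converges to a point of $S^2$. Both limits fix this point. But by Chuckrow's theorem they generate a discrete free group of rank two, a contradiction.
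\end{proof}

\subsection{The thin part}
For a maximal cyclic subgroup $Z<\Gamma$, let $T_j(Z)\subset\Hy$ be the set of points moved less than $\ep_0$ by a nontrivial element of $\rho_j(Z)$. If nonempty, it is a tube of some radius $r_j(Z)$ about the axis, or a horoball, in which case we put $r_j(Z)=\infty$. The radius tends to infinity as the translation length tends to $0$.

Let $T$ be a horoball or a tube of radius $r\ge1$, and let $d_\partial$ be the flat path metric of $\partial T$. For $p\in\partial T$ and $0\le t\le r$, let $p_t$ be the point at distance $t$ along the inward normal. Then
\begin{equation}\label{radial}
d(p_t,q_t)\le2e^{-t}d_\partial(p,q),\qquad
d(p_t,q_{t'})\le a\ \Longrightarrow\ d_\partial(p,q)\le C(a)\,e^{t}.
\end{equation}
For a horoball this is immediate. For a tube, use the metric $d\varrho^2+\sinh^2\!\varrho\,d\theta^2+\cosh^2\!\varrho\,dz^2$, and note that in the second statement both $|\Delta z|$ and $|\Delta\theta|$ are at most $C(a)e^{t-r}$.

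An isometry $\gamma$ of complex length $\ell+i\vartheta$ moves a point $x$ at distance $\varrho$ from its axis according to
\[
\sinh^2\tfrac12d(x,\gamma x)=\sinh^2\tfrac\ell2\cosh^2\!\varrho+\sin^2\tfrac\vartheta2\sinh^2\!\varrho .
\]
Consequently:
\begin{itemize}
\item[($*$)] Moving $x$ a distance $t$ toward the axis multiplies $\sinh\frac12d(x,\gamma x)$ by at most $2e^{-t}$. The same holds for motion toward the fixed point of a parabolic.
\end{itemize}

\begin{proposition}\label{QI}
There is an equivariant quasi-isometry $\hat F:\Hy\to\Hy$ that agrees with $F$ on the $\ep_0$-thick part.
\end{proposition}

\begin{proof}
\emph{Matching the boundaries.} Suppose that $T_1(Z)$ and $T_2(Z)$ are nonempty, and let $p\in\partial T_1(Z)$. By Proposition \ref{thick}(1), some nontrivial element of $Z$ moves $F(p)$ a bounded distance. So by ($*$), $F(p)$ is within a bounded distance of $T_2(Z)$. By Proposition \ref{thick}(2) and ($*$), it is not deep inside $T_2(Z)$. Thus there is $c$, independent of $Z$, such that $F(\partial T_1(Z))$ lies within $c$ of $\partial T_2(Z)$, and likewise for $G$.

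Let $\mathcal Z$ be the set of $Z$ with $r_1(Z),r_2(Z)\ge c+1$. It contains all the parabolic subgroups. Let $Y_j$ be the complement of the $T_j(Z)$ with $Z\in\mathcal Z$. We claim that $Y_j$ is $\ep$-thick for some $\ep>0$.

Choose $\delta<\ep_0$ so that translation length at most $10\delta$ forces radius at least $c+1$. If $\rho_1(Z)$ has translation length less than $\delta$, some point of $T_1(Z)$ has least displacement exactly $\delta$. By Proposition \ref{thick}(1), for all but finitely many conjugacy classes of $Z$, the map $F$ is $10$-Lipschitz along the corresponding geodesic loop. Then $\rho_2(Z)$ has translation length at most $10\delta$, and $Z\in\mathcal Z$. So translation lengths are bounded below outside $\mathcal Z$. This proves the claim for $Y_1$, and $Y_2$ is symmetric.

\emph{Matching the radii.} For $Z\in\mathcal Z$, compose $F$ and $G$ with radial projections to obtain maps
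\[
f:\partial T_1(Z)\to\partial T_2(Z),\qquad g:\partial T_2(Z)\to\partial T_1(Z).
\]
By Proposition \ref{thick} and \eqref{radial} there is $L$, independent of $Z$, such that in the flat metrics $f$ and $g$ are $L$-Lipschitz, and $gf$ and $fg$ move points at most $L$.

If $Z$ is loxodromic, the two boundaries are cylinders of circumference $2\pi\sinh r_j(Z)$. If one circumference exceeds $2L$, then $gf$ or $fg$ is homotopic to the identity. In that case both $f$ and $g$ are nontrivial on $\pi_1$, so the circumferences agree up to a factor of $L$. Otherwise both are at most $2L$. In either case $|r_1(Z)-r_2(Z)|\le C$.

\emph{The extension.} Put $\hat F=F$ on $Y_1$. On $T_1(Z)$, for $Z\in\mathcal Z$, put
\[
\hat F(p_t)=f(p)_s,\qquad s=\min\{t,r_2(Z)\},
\]
making an equivariant choice of $p$ for points on the axis. Note that $t-C\le s\le t$. Define $\hat G$ in the same way.

On any bounded neighborhood of $Y_1$, the map $F$ is Lipschitz and $\hat F$ is a bounded distance from $F$. If two points $p_t,q_{t'}$ of $T_1(Z)$ are at distance at most $1$, then \eqref{radial} gives $d_\partial(fp,fq)\le Ce^t$. Hence $d(f(p)_s,f(q)_s)\le Ce^{t-s}\le C$. It follows that $\hat F$ takes points at distance at most $1$ to points at bounded distance, and so does $\hat G$. The same estimate shows that the choices on the axes matter only up to bounded error.

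On $Y_1$, the map $\hat G\hat F$ has bounded displacement by Proposition \ref{thick}(2),(3). On $T_1(Z)$, the point $\hat G\hat F(p_t)$ is within a bounded distance of $(gf(p))_s$, hence of $p_s$, and hence of $p_t$. Similarly $\hat F\hat G$ has bounded displacement. So $\hat F$ is a quasi-isometry.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the Ending Lamination Theorem for Surface Groups]
The quasi-isometry $\hat F$ extends to a quasiconformal homeomorphism $\Phi$ of $S^2$, possibly reversing orientation, that conjugates $\rho_1$ to $\rho_2$.

Suppose that $\Omega_1\ne\emptyset$. As $x\to\xi\in\Omega_1$, the point $x$ is eventually $\ep_0$-thick and $m_x\to\delta_{\varphi(\xi)}$. Hence $\hat F(x)=F(x)\to\varphi(\xi)$. So $\Phi=\varphi$ on $\Omega_1$, and $\Phi$ is a M\"obius transformation by Theorem \ref{sullivan}.

Suppose that $\Omega_1=\emptyset$. Then Theorem \ref{sullivan} shows that $\Phi$ is conformal or anticonformal, so it induces an isometry $N_1\to N_2$ respecting the markings. Take curves converging to the lamination of a degenerate end. Their geodesic representatives exit on the same side in both manifolds, and the isometry takes one sequence of geodesics to the other. So it does not interchange top and bottom. Since it respects the markings, it preserves orientation. Thus $\Phi\in\PSL$ in this case too.
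\end{proof}

\end{document}
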